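\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm e}

\title[Optimal rates at singular points]
{Optimal convergence rates at singular points of the superconductivity free boundary problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the optimal rate of convergence to the blow-up at singular points of the superconductivity problem, in every dimension and on every stratum. If the blow-up has rank $k$, the rate is $r^{1/2}$ for $k=1$, $\exp(-c\sqrt{|\log r|})$ for $k=2$, and $|\log r|^{-2/(k-2)}$ for $k\ge3$. The last two rates are new and sharp even for the classical obstacle problem. We deduce that the top stratum lies locally in a $C^{2,\alpha}$ hypersurface for every $\alpha<1/2$.
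\end{abstract}

\maketitle

\section{Introduction}

This paper concerns singular free boundary points of distributional solutions of
\begin{equation}\label{maineq}
 \Delta u=\chi_{\{|Du|>0\}}\qquad\text{in an open set }D\subset\R^n,\quad n\ge2.
\end{equation}
We write $\Omega(u)=\{|Du|>0\}$, $\Lambda(u)=\{Du=0\}$ and $\Gamma(u)=\partial\Omega(u)\cap D$.

The equation arises in the mean-field theory of superconductivity. Solutions are locally $C^{1,1}$ by Caffarelli and Salazar \cite{CS}, and the regular part of $\Gamma(u)$ was analyzed by Caffarelli, Salazar and Shahgholian \cite{CSS}. Chen, Feng, Li and Wang \cite{CFLW} recently proved that the blow-up at a singular point is unique and varies continuously with the point. They concluded that the singular set is covered by countably many $C^1$ manifolds. Their modulus of continuity comes from compactness, so it gives no rate.

Rates have been studied mostly for the classical obstacle problem $\Delta u=\chi_{\{u>0\}}$, $u\ge0$, whose solutions also solve \eqref{maineq}. There the $C^1$ stratification is due to Caffarelli \cite{Ca}. Colombo, Spolaor and Velichkov \cite{CSV} obtained the rate $|\log r|^{-2/(n-1)}$ from an epiperimetric inequality, and suggested that solutions might satisfy a better one. Figalli and Serra \cite{FS} proved a power rate on the top stratum, which is $O(r)$ by the frequency gap of Franceschini and Savin \cite{FrS}. They also found \emph{anomalous} points in the lower strata, where no power rate holds. To our knowledge, the true rate at these points was not known.

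The no-sign obstacle problem $\Delta u=1-\chi_{\{u=|Du|=0\}}$ is another special case of \eqref{maineq}. Its singular set was stratified in \cite{CaSh}, and uniqueness of blow-ups was proved in \cite{CFL}. Jeon and Shahgholian \cite{JS} extended part of the theory of \cite{FS} to this problem, leaving the top stratum open. In the plane, Sakai's theorem on Schwarz functions \cite{Sa} describes the free boundary for all three problems, so our interest is in $n\ge3$.

For $x\in\Gamma(u)$ put $u_{x,r}(y)=r^{-2}(u(x+ry)-u(x))$. The singular set $\Sigma(u)$ consists of the points at which $u_{x,r}$ converges, as $r\downarrow0$, to a polynomial $q_x(y)=\frac12y\cdot A_xy$, where $A_x$ is symmetric with trace one. Let $\Sigma_d(u)=\{x\in\Sigma(u):\dim\ker A_x=d\}$. The rate depends on the rank $k=n-d$. With a small constant $c_n>0$, define
$$
 \omega_1(r)=r^{1/2},\qquad
 \omega_2(r)=\exp\big(-c_n\sqrt{|\log r|}\big),\qquad
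 \omega_k(r)=|\log r|^{-\frac2{k-2}}\quad(k\ge3).
$$

\begin{theorem}\label{rates}
Let $u$ solve \eqref{maineq}, let $x_0\in\Sigma_d(u)$ and $k=n-d$. There are $\rho,C>0$ such that
$$
 \|u_{x,r}-q_x\|_{L^\infty(B_1)}\le C\omega_k(r),\qquad
 \|A_x-A_{x'}\|\le C\omega_k(|x-x'|)
$$
for all $x,x'\in\Sigma_d(u)\cap B_\rho(x_0)$ and $0<r<\rho$. If $d=0$ or $A_{x_0}$ has a negative eigenvalue, then $u$ is analytic near $x_0$.
\end{theorem}

\begin{theorem}\label{manifolds}
Let $u$ solve \eqref{maineq}. For every $\alpha\in(0,1/2)$, the stratum $\Sigma_{n-1}(u)$ is locally contained in one hypersurface of class $C^{2,\alpha}$. For $1\le d\le n-2$, the stratum $\Sigma_d(u)$ is locally contained in one $d$-dimensional manifold of class $C^{1,\omega_{n-d}}$. The points of $\Sigma_0(u)$ are isolated.
\end{theorem}

\begin{theorem}\label{sharp}
For each $1\le k\le n-1$ there are a solution of \eqref{maineq} with $0\in\Sigma_{n-k}(u)$ and constants $c,C>0$ such that, for all small $r$,
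$$
 \|u_{0,r}-q_0\|_{L^\infty(B_1)}\ge
 \begin{cases}
 c\,\omega_k(r),&k\ne2,\\
 \exp\big(-C\sqrt{|\log r|}\big),&k=2.
 \end{cases}
$$
For $k\ge2$ the example solves the classical obstacle problem, and the lower bound holds at every anomalous point of rank $k$ of that problem.
\end{theorem}

Thus Theorem~\ref{rates} is optimal on every stratum of positive dimension, apart from the value of $c_n$. We do not determine the best $c_n$, and we do not claim that the regularity in Theorem~\ref{manifolds} is optimal.

Let us outline the argument. As in \cite{CFLW}, we follow the Hessian of the smooth part of $u$ through the scales. If it differs from the limit by $a$, it has an eigenvalue of order $-a$. A De Giorgi iteration shows that such an eigenvalue forces $\Lambda(u)$ to have density at least of order $a^{k/2}$ when $k\ge3$, with analogous bounds for $k=1,2$. This replaces the constraint $u\ge0$ and leads to a differential inequality, which gives $\omega_k$ for $k\ge2$ and some power of $r$ for $k=1$.

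The exponent $1/2$ needs two more ingredients. The first is a convexity formula for the Dirichlet energy. It plays the role of Almgren's formula in \cite{FS}, but does not involve the unknown values of $u$ on $\Lambda(u)$. The second is the absence of homogeneities in $(2,5/2)$ for the linearized problem. We prove this by symmetrizing either the normal derivative or a tangential second derivative, depending on the size of the contact cone.

\section{Preliminaries}

\subsection{Known results}
Adding a dummy variable does not change the rank of a blow-up, and the planar statements follow by restriction to a slice. We therefore assume $n\ge3$. We abbreviate $\Lambda=\Lambda(u)$ and use the following facts.
\begin{enumerate}
\item[(F1)] Solutions belong to $C^{1,1}_{\rm loc}$, and so $D^2u=0$ a.e.\ on $\Lambda$. If $x_j\in\Gamma(u)$ remain in a compact subset of $D$ and $r_j\to0$, a subsequence of $u_{x_j,r_j}$ converges in $C^1_{\rm loc}(\R^n)$ to a global solution, which is convex or a quadratic polynomial \cite[Theorem~2.14, Proposition~3.17, Theorem~5.2]{PSU}.
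\item[(F2)] The map $x\mapsto A_x$ is continuous on $\Sigma(u)$, and $u_{x,r}\to q_x$ in $C^1(\overline B_1)$, uniformly for $x\in\Sigma(u)$ in compact subsets of $D$ \cite[Theorem~1.1 and Section~3.4]{CFLW}.
\end{enumerate}
A continuous nonnegative function that is harmonic where it is positive is subharmonic. This applies to $|\partial_eu|$ for every direction $e$. The local $L^\infty$ and $H^1$ norms of a nonnegative subharmonic function are controlled by its $L^1$ norm on a larger ball.

Let $\Phi(y)=|y|^{2-n}/((n-2)|\partial B_1|)$, so that $-\Delta\Phi=\delta_0$. Given a subspace $L$, we write $D_L$ for the gradient along $L$ and $y_\perp$ for the component of $y$ orthogonal to $L$. Finally,
$$
 \gamma_1(s)=s,\qquad\gamma_2(s)=s\log(\ee+1/s),\qquad\gamma_k(s)=s^{2/k}\quad(k\ge3).
$$

\subsection{Normalized solutions}
A solution in $B_2$ is called \emph{normalized} if $0\in\Sigma_d(u)$ with $d\ge1$, $u(0)=0$, $A_0\ge0$, and $w=u-q_0$ and $L=\ker A_0$ satisfy
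\begin{equation}\label{norm}
 |Dw(y)|\le|y|\quad\text{in }B_2,\qquad |y_\perp|\le\frac{|y|}{4n}\quad\text{on }\Lambda.
\end{equation}
Suppose that $x_0\in\Sigma_d(u)$, $d\ge1$ and $A_{x_0}\ge0$. By (F2), the nonzero eigenvalues of $A_x$ have a positive lower bound for $x\in\Sigma_d(u)$ near $x_0$, and $|A_x(y-x)|=o(|y-x|)$ uniformly for $y\in\Lambda$. Hence there is $\rho>0$ such that $u_{x,\rho}$ is normalized for all $x\in\Sigma_d(u)\cap B_\rho(x_0)$. Constants in estimates for normalized solutions depend only on $n$ unless we say otherwise.

\section{Proofs of the main results}

\subsection{A lower bound for the inactive set}
The next proof follows the pattern of De Giorgi's iteration for nonlocal equations; compare \cite{DKP}.

\begin{lemma}\label{clean}
For $K\ge1$ there is $\eps=\eps(n,K)>0$ with the following property. Let $u$ solve \eqref{maineq} in $B_1$, let $N=\Phi*\chi_{\Lambda\cap B_1}$, and let $L$ be a subspace of codimension $k\ge1$. Suppose that, for some $a>0$ and some unit vector $e$,
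$$
 \partial_{ee}(u-N)\le-a\ \text{ and }\ |D_LN|\le Ka\quad\text{in }B_{1/4},
 \qquad\gamma_k(|\Lambda\cap B_1|)\le\eps a.
$$
Then $|\Lambda\cap B_{1/8}|=0$.
\end{lemma}

\begin{proof}
Put $\chi=\chi_{\Lambda\cap B_1}$, $d=n-k$ and $m=|\Lambda\cap B_1|$. Note that $m\le C\eps a$.

The operator $Tf=\partial_{ee}(\Phi*f)$ has multiplier $-(\xi\cdot e)^2/|\xi|^2\le0$. It is the sum of a multiple of the identity and a singular integral with the even kernel $\partial_{ee}\Phi$. For Lipschitz $\phi$, symmetrizing in $x$ and $y$ gives
$$
 \int\phi^2\chi\,T\chi-\int\phi\chi\,T(\phi\chi)
 =\frac12\iint(\phi(x)-\phi(y))^2\partial_{ee}\Phi(x-y)\chi(x)\chi(y)\,dx\,dy.
$$
The second integral on the left is nonpositive. Since $D^2u=0$ a.e.\ on $\Lambda$, we have $T\chi\ge a$ a.e.\ on $\Lambda\cap B_{1/4}$. For $\phi$ supported in $B_{1/4}$ it follows that
\begin{equation}\label{cacc}
 a\int\phi^2\chi\le C\iint\frac{(\phi(x)-\phi(y))^2}{|x-y|^n}\chi(x)\chi(y)\,dx\,dy.
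\end{equation}

We also need that, for $E\subset B_1$, $x\in B_{1/4}$ and $0<\delta\le1$,
\begin{equation}\label{average}
 \text{the mean of $\Phi*\chi_E$ over $x+(L\cap B_\delta)$ is at most }C\delta^{-d}\gamma_k(|E|).
\end{equation}
Indeed, with $s=|(x-y)_\perp|$, the integral of $\Phi(\cdot-y)$ over this $d$-dimensional disc is bounded by $C$, $C\log(4/s)$ or $Cs^{2-k}$ for $k=1$, $k=2$ or $k\ge3$, respectively. Integrate over $y\in E$, splitting at $s=|E|^{1/k}$.

Let $B^j$ be the ball about $0$ of radius $r_j=(1+2^{-j})/8$. Put $m_j=|\Lambda\cap B^j|$ and $\ell_j=(r_j-r_{j+1})/4=2^{-j-6}$. Fix $\tau=\tau(n)\le2^{-n-1}$ such that $\gamma_k(\tau s)\le4^{-n}\gamma_k(s)$ for all $s>0$. We show by induction that $m_j\le\tau^jm$, which proves the lemma.

The case $j=0$ is clear, so assume the bound up to $j$. Let $B'$ and $B''$ have radii $r_{j+1}+\ell_j$ and $r_{j+1}+2\ell_j$. The distance from $B''$ to $B^i\setminus B^{i+1}$ is at least $\ell_i$ for $i<j$. Hence
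\begin{equation}\label{tail}
 \int_{B_1\setminus B^j}\frac{\chi(y)}{|x-y|^n}\,dy\le Cm+C\sum_{i<j}2^{ni}m_i\le C\eps a
 \qquad(x\in B'').
\end{equation}
For small $\eps$, the potential $N_j=\Phi*\chi_{\Lambda\cap B^j}$ therefore satisfies $|D_LN_j|\le2Ka$ in $B''$. Use \eqref{average} with $\delta=\delta_04^{-j}$, where $\delta_0\le2^{-6}$. Since $\gamma_k(m_j)\le4^{-nj}\eps a$ and $d\le n-1$,
$$
 \sup_{B'}N_j\le2Ka\delta+C\delta^{-d}\gamma_k(m_j)\le C4^{-j}a\,(K\delta_0+\delta_0^{-d}\eps).
$$
Choose $\phi$ supported in $B'$, equal to $1$ on $B^{j+1}$, with $|D\phi|\le2/\ell_j$. By symmetry we may restrict the double integral in \eqref{cacc} to $x\in B'$, at the cost of a factor $2$. By \eqref{tail}, the part with $y\notin B^j$ is absorbed on the left. The part with $y\in B^j$ is at most $C4^jm_j\sup_{B'}N_j$. Thus
$$
 m_{j+1}\le C(K\delta_0+\delta_0^{-d}\eps)\,m_j\le\tau m_j,
$$
if first $\delta_0$ and then $\eps$ is chosen small.
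\end{proof}

\begin{lemma}\label{semiconvex}
\textup{(a)} Let solutions $u_j$ converge uniformly in $B_2$ to a nonconvex quadratic polynomial $q$ with $\Delta q=1$. Then $|\Lambda(u_j)\cap B_{1/8}|=0$ for large $j$.

\textup{(b)} For every solution $u$ and unit vector $e$, the function $(\partial_{ee}u)^-=\max\{-\partial_{ee}u,0\}$ has a continuous subharmonic representative.
\end{lemma}

\begin{proof}
(a) Since $\chi_{\Lambda(u_j)}=1-\Delta u_j\to0$ in distributions, $|\Lambda(u_j)\cap B_1|\to0$. The potentials $N_j$ of these sets tend to zero uniformly. Hence the harmonic functions $u_j-N_j-q$ tend to zero in $C^2(\overline B_{1/4})$. Apply Lemma~\ref{clean} with $L=\{0\}$.

(b) Let $Z\subset\Lambda$ be the support of the measure $\chi_\Lambda\,dy$. Outside $Z$ we have $\Delta u=1$. Define $f=(\partial_{ee}u)^-$ outside $Z$ and $f=0$ on $Z$. Then $f=(\partial_{ee}u)^-$ a.e., and it suffices to show that $f$ is continuous.

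If not, there are $y_j\notin Z$ tending to a point of $Z$ with $\partial_{ee}u(y_j)\le-a<0$. Let $x_j\in Z$ be nearest to $y_j$, and put $r_j=|x_j-y_j|$. As $\Delta u=1$ in $B_{r_j}(y_j)$, the set $\Omega(u)$ is dense in this ball, so $x_j\in\Gamma(u)$. By (F1) and interior estimates, a subsequence of $u_{x_j,r_j}$ converges to a global solution $v$ such that $\Delta v=1$ in a unit ball and $\partial_{ee}v\le-a$ at its center. So $v$ is not convex, and it must be a quadratic polynomial. Now (a) contradicts $x_j\in Z$.
\end{proof}

\subsection{The differential inequality}\label{ode}

\begin{lemma}\label{decay}
Let $u$ be normalized and $k=n-d$. If $k\ge2$, then $|w(y)|\le C|y|^2\omega_k(|y|)$ in $B_{1/8}$. If $k=1$, there is $\sigma_0=\sigma_0(n)\in(0,1/2)$ such that $\int_{B_r}|Dw|^2\le Cr^{n+2+2\sigma_0}$ for $r\le1$.
\end{lemma}

\begin{proof}
For $0<r\le1$ define
$$
 N_r=\Phi*\chi_{\Lambda\cap B_r},\qquad h_r=w-N_r,\qquad\vartheta(r)=r^{-n}|\Lambda\cap B_r|.
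$$
The function $h_r$ is harmonic in $B_r$, and $|h_1|\le C$. (The matrix $A_0+D^2h_r(0)$ obeys the same evolution law as the corrected projection matrix of \cite{CFLW}.) By (F2), $w=o(|y|^2)$ and $\vartheta(r)\to0$. The mean of $N_r$ over $B_r$ is at most $Cr^2\vartheta(r)$, so $D^2h_r(0)\to0$ as $r\to0$. For $s<r$ we have
\begin{equation}\label{hdiff}
 h_s=h_r+\Phi*\chi_{\Lambda\cap(B_r\setminus B_s)}.
\end{equation}
By \eqref{norm}, the trace of $D^2\Phi$ on $L$ satisfies
$$
 \tr_LD^2\Phi(y)=\frac{n(1-|y_\perp|^2/|y|^2)-d}{|\partial B_1|\,|y|^n}\ge\frac c{|y|^n}\qquad(y\in\Lambda).
$$
Let $s\to0$ in \eqref{hdiff} and use $w(0)=|Dw(0)|=0$. We find that $\int_{\Lambda\cap B_1}|y|^{-n}\le C$ and
\begin{equation}\label{jets}
 D^jh_r(0)=-\int_{\Lambda\cap B_r}(D^j\Phi)(-y)\,dy\quad(j=0,1,2),\qquad
 \tr_LD^2h_r(0)\le-c\int_{\Lambda\cap B_r}|y|^{-n}\,dy.
\end{equation}

Set
$$
 a(r)=\int_0^r\frac{\vartheta(s)}s\,ds,\qquad
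 b(r)=r+r\int_r^1\frac{\vartheta(s)}{s^2}\,ds,\qquad G=2a+b.
$$
Then $rG'=\vartheta+b$, and $\int_{\Lambda\cap B_r}|y|^{-n}=\vartheta+na$ by Fubini's theorem. In particular $G$ is increasing and $G\le C$. Since $r^n\vartheta(r)$ is nondecreasing, $\vartheta\le Cb$. From \eqref{hdiff},
\begin{equation}\label{third}
 \sup_{B_{r/2}}|D^3h_r|\le C+C\int_{\Lambda\cap(B_1\setminus B_r)}|y|^{-n-1}\,dy\le\frac{Cb(r)}r.
\end{equation}
Combining \eqref{jets}, \eqref{third} and $\int_{B_r}|DN_r|\le Cr^{n+1}\vartheta(r)$, we get
\begin{equation}\label{L1}
 \sup_{B_{r/2}}\big(|h_r|+r|Dh_r|\big)\le Cr^2G(r),\qquad
 \int_{B_{r/2}}|Dw|\le Cr^{n+1}G(r).
\end{equation}
For $e\in L$ the function $|\partial_ew|=|\partial_eu|$ is subharmonic. Hence $|D_LN_r|\le CrG(r)$ in $B_{r/4}$.

We claim that
\begin{equation}\label{loj}
 G(r)\le C\gamma_k\big(rG'(r)\big)\qquad(0<r\le1).
\end{equation}
Let $M$ be a large dimensional constant. If $a(r)\le Mb(r)$, then \eqref{loj} follows from $b\le C\gamma_k(b)$. Suppose $a(r)>Mb(r)$, so that $G(r)\le3a(r)$. By \eqref{jets} and \eqref{third} there is a unit vector $e\in L$ with
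$$
 \partial_{ee}(u-N_r)=\partial_{ee}h_r\le-ca(r)\qquad\text{in }B_{r/2}.
$$
Lemma~\ref{clean} applies to $u_{0,r}$, with $K$ independent of $M$. It shows that either $\gamma_k(\vartheta(r))\ge\eps ca(r)$ or $\vartheta(r/8)=0$. The second alternative gives $a(r)\le C\vartheta(r)\le Cb(r)$, which is false for large $M$. The first gives \eqref{loj}.

In the variable $\tau=\log(1/r)$, inequality \eqref{loj} says that $-dG/d\tau$ is at least
$$
 cG\quad(k=1),\qquad \frac{cG}{\log(\ee+1/G)}\quad(k=2),\qquad cG^{k/2}\quad(k\ge3).
$$
Integration yields $G(r)\le Cr^c$ for $k=1$, and $G(r)\le C\omega_k(r)$ for $k\ge2$ and $r\le1/2$. The assertion for $k=1$ now follows from \eqref{L1} and $|Dw|\le|y|$.

For the pointwise bound, note that $w\ge h_r\ge-Cr^2G(r)$ in $B_{r/2}$. The function $z=y\cdot Dw$ is harmonic in $\Omega(u)$ and equals $-2q_0\le0$ on $\Lambda$. So $z^+$ is subharmonic, and \eqref{L1} gives $z(y)\le C|y|^2G(4|y|)$. Integrating along rays, we conclude that $|w(y)|\le C|y|^2G(4|y|)$.
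\end{proof}

\subsection{A gap in the homogeneities}
The use of symmetrization for homogeneities goes back to \cite{FH}, and the first eigenvalue of the slit sphere is the key to \cite{AC}. The last step of the proof below resembles the argument of \cite{FrS}.

\begin{lemma}\label{gap}
Let $W$ be locally Lipschitz and superharmonic in $\R^n$, even in $y_n$, harmonic in $\{y_n\ne0\}$, and homogeneous of degree $\lambda\in(2,5/2)$. For each unit vector $e\perp e_n$, assume that $\partial_eW\in H^1_{\rm loc}$, and that $\phi=|\partial_eW|$ and $\phi=(\partial_{ee}W)^-$ are subharmonic $H^1_{\rm loc}$ functions satisfying
\begin{equation}\label{compl}
 \int DW\cdot D(\eta\phi)=0\qquad\text{for all }\eta\in C_c^\infty(\R^n).
\end{equation}
Then $W=0$.
\end{lemma}

\begin{proof}
Let $V=-\partial_nW$ in $\R^n_+=\{y_n>0\}$. Since $\partial_{nn}W=-\Delta'W$, where primes refer to the first $n-1$ variables, $V$ is locally $H^1$ up to the boundary. Let $g$ be its trace. By Green's formula, $-\Delta W$ is the measure with density $2g$ on $\{y_n=0\}$, so $g\ge0$. By \eqref{compl}, the traces of $\partial_eW$ and $(\partial_{ee}W)^-$ vanish a.e.\ on $\{g>0\}$.

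\emph{Step 1: two energy inequalities.} On the hemisphere $S_+=\partial B_1\cap\R^n_+$ consider the quadratic form
$$
 E_\mu(\phi)=\int_{S_+}\big(|\nabla\phi|^2-\mu(\mu+n-2)\phi^2\big).
$$
Fix a radial cutoff $\eta\ge0$, $\eta\not\equiv0$, and put $\mathcal E(\phi)=\int_{\R^n_+}D\phi\cdot D(\eta\phi)$. If $\phi$ is homogeneous of degree $\mu>0$, polar coordinates give $\mathcal E(\phi)=E_\mu(\phi)\int_0^\infty\eta\,r^{2\mu+n-3}dr$. By subharmonicity and evenness,
\begin{equation}\label{energy1}
 E_{\lambda-1}(\partial_eW)\le0,\qquad E_{\lambda-2}\big((\partial_{ee}W)^-\big)\le0\qquad(e\perp e_n).
\end{equation}
If $\phi$ is harmonic and smooth up to the boundary, then $\mathcal E(\phi)=-\int_{\{y_n=0\}}\eta\phi\,\partial_n\phi$. For $U=W(\cdot+se_n)$, $s>0$, this gives
$$
 \mathcal E(\partial_nU)-\sum_{i<n}\mathcal E(\partial_iU)
 =\int_{\{y_n=0\}}\eta\dv'(\partial_nU\,D'U)
 =-\int_{\{y_n=0\}}\partial_nU\,D'U\cdot D'\eta.
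$$
As $s\downarrow0$ the right side tends to $\int g\,D'W\cdot D'\eta=0$. Hence
\begin{equation}\label{energy2}
 E_{\lambda-1}(V)\le0.
\end{equation}

\emph{Step 2: the slit sphere.} Let $X$ be the space of $\phi\in H^1(S_+)$ whose trace vanishes on $\{y_n=0,\ y_1<0\}$. Write the eigenvalues of the Dirichlet integral on $X$ as $\mu(\mu+n-2)$ with $\mu\ge0$. The positive function $\phi_0=\operatorname{Re}(y_1+iy_n)^{1/2}$ is the first eigenfunction, with $\mu=1/2$.

Take any eigenfunction with $\mu<3/2$ and extend it homogeneously. By difference quotients, its derivatives in $y_2,\dots,y_{n-1}$ are $H^1_{\rm loc}$ solutions of the same mixed problem. They have degree $\mu-1\in[-1/2,1/2)$, so they vanish. The eigenfunction thus depends only on $(y_1,y_n)$, and it is a multiple of $\phi_0$. Consequently $E_{\lambda-2}$ is positive definite on $X$, and $E_{\lambda-1}$ is positive definite on $X\cap\phi_0^\perp$.

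Write points of $S_+$ as $(\xi\cos s,\sin s)$ with $\xi\in S^{n-2}$. For $\phi\in H^1(S_+)$, obtain $\phi^*$ by replacing each $\phi(\cdot,s)$ with its symmetric decreasing rearrangement about $e_1$. Rearrangement on $S^{n-2}$ preserves the distribution function, does not increase the Dirichlet integral, and is a contraction in $L^2$; see \cite{Ba}. These properties need no sign condition. The contraction property controls $\partial_s\phi^*$ and shows that rearrangement commutes with the trace. Therefore $E_\mu(\phi^*)\le E_\mu(\phi)$. Moreover, $\phi^*\in X$ if the trace of $\phi$ is nonnegative and vanishes on at least half of the equator, in measure.

\emph{Step 3: the dichotomy.} Since $V$ is harmonic and $y_n$ vanishes on the equator, the associated bilinear form satisfies $E_{\lambda-1}(V,y_n)=0$. Also $E_{\lambda-1}(y_n)<0$, because $\lambda-1>1$.

Suppose first that $\{g>0\}$ covers at most half of the equator. Then $V^*\in X$. As $y_n=\sin s$, the quantity $E_{\lambda-1}(\phi,y_n)$ depends only on the means of $\phi$ over the slices. So $E_{\lambda-1}(V^*,y_n)=0$. Choose $(\alpha,\beta)\ne(0,0)$ with $\alpha V^*+\beta y_n\perp\phi_0$. By \eqref{energy2},
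$$
 0\le E_{\lambda-1}(\alpha V^*+\beta y_n)\le\beta^2E_{\lambda-1}(y_n).
$$
Hence $\beta=0$, and positive definiteness gives $V^*=0$. Thus $V=0$.

Suppose now that $\{g>0\}$ covers at least half of the equator. For $e\perp e_n$, the rearrangement of $(\partial_{ee}W)^-$ lies in $X$, so it vanishes by \eqref{energy1}. Then $\partial_nV=\Delta'W\ge0$ in $\R^n_+$. Since $g\ge0$, we get $V\ge0$. Integration by parts gives
$$
 0=E_{\lambda-1}(V,y_n)=\big(n-1-(\lambda-1)(\lambda+n-3)\big)\int_{S_+}Vy_n-\int_{\partial S_+}g.
$$
The coefficient is negative, so again $V=0$.

In both cases $W$ is harmonic in $\R^n$. Its degree is not an integer, so $W=0$.
\end{proof}

\subsection{The top stratum}
In this subsection $u$ is normalized and $k=1$, with $q_0=y_n^2/2$. For $t\le0$ write $w_t(y)=\ee^{-2t}w(\ee^ty)$, $z_t=y\cdot Dw_t$, $\Lambda_t=\ee^{-t}\Lambda$, and
$$
 J(t)=\int_{B_1}|Dw_t|^2,\qquad m(t)=\int_{\Lambda_t\cap B_1}q_0.
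$$

\begin{lemma}\label{convex}
We have $\sup_{B_{1/4}}|Dw_t|\le CJ(t)^{1/2}$. Moreover, $J'$ is locally Lipschitz, and for every $\sigma$ and a.e.\ $t$,
\begin{equation}\label{convexity}
 (\ee^{-2\sigma t}J)''\ge4\ee^{-2\sigma t}\Big(\int_{B_1}|Dz_t-(2+\sigma)Dw_t|^2-(n+2)m\Big).
\end{equation}
\end{lemma}

\begin{proof}
The gradient bound is obtained as in \cite{FS}, with Lemma~\ref{semiconvex} in place of the sign condition. Let $\delta=J(t)^{1/2}$ and let $e\perp e_n$ be a unit vector. Since $|\partial_ew_t|$ is subharmonic, the $L^\infty$ and $H^1$ norms of $\partial_ew_t$ in $B_{3/4}$ are at most $C\delta$. Lemma~\ref{semiconvex}(b) then gives $\partial_{ee}w_t\ge-C\delta$ in $B_{1/2}$. As $\Delta w_t\le0$, we get $\partial_{nn}w_t\le C\delta$ there. By \eqref{norm}, $w_t$ is harmonic in $B_1\cap\{|y_n|>1/12\}$, so $|\partial_nw_t|\le C\delta$ on $B_{1/2}\cap\{|y_n|=1/4\}$. Integration along vertical segments bounds $\partial_nw_t$ in $B_{1/4}$ from both sides.

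Put $I=\int_{B_1}|Dz_t|^2$, $H=\int_{\partial B_1}z_t^2$ and $\chi=\chi_{\Lambda_t}$. We have $\Delta w_t=-\chi$, while $z_t=-2q_0$ and $y\cdot Dz_t=-4q_0$ a.e.\ on $\Lambda_t$. Since $\partial_tw_t=z_t-2w_t$,
\begin{equation}\label{Jprime}
 \tfrac12J'+2J=\int_{B_1}Dw_t\cdot Dz_t=H-2m.
\end{equation}
In distributions, $\dv(Dz_t+y\chi)=(n-2)\chi$. As $z_t$ is Lipschitz, it follows that
$$
 \dv\big(z_t(Dz_t+y\chi)\big)=|Dz_t|^2-2nq_0\chi.
$$
Also $m'=\int_{\partial B_1}q_0\chi-(n+2)m$. For a.e.\ $t$ the divergence theorem therefore gives
$$
 \tfrac12H'+2H=\int_{\partial B_1}z_t\partial_\nu z_t
 =I-2nm+2\int_{\partial B_1}q_0\chi=I+2m'+4m.
$$
Differentiating \eqref{Jprime}, we obtain $J''=4I-8J'-16J+4m'$. By \eqref{Jprime} again,
$$
 J''-4\sigma J'+4\sigma^2J=4\int_{B_1}|Dz_t-(2+\sigma)Dw_t|^2+4m'.
$$
It remains to use $m'\ge-(n+2)m$.
\end{proof}

\begin{lemma}\label{top}
We have $|Dw(y)|\le C|y|^{3/2}$ in $B_1$.
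\end{lemma}

\begin{proof}
By Lemma~\ref{convex} and \eqref{norm}, it suffices to prove $J(t)\le C\ee^t$. Suppose that $J(t)\le C_0\ee^{2\sigma_0t}$ for $t\le0$, where $0<\sigma_0<1/2$. We will replace $\sigma_0$ by $\sigma_1=\min\{5\sigma_0/4,1/2\}$, with a new constant depending only on $n,\sigma_0,C_0$. Starting from Lemma~\ref{decay}, finitely many such steps reach $1/2$.

On $\Lambda_t$ we have $|y_n|=|Dw_t|$. The gradient bound at the scale $t+2$ thus gives $m(t)\le C\ee^{3\sigma_0t}$ for $t\le-2$, and this is trivial for $-2\le t\le0$. Set $\widetilde J=J+C_1\ee^{3\sigma_0t}$ and $Y_\sigma=\ee^{-2\sigma t}\widetilde J$. If $C_1=C_1(n,\sigma_0,C_0)$ is large, then \eqref{convexity} implies
\begin{equation}\label{Y}
 Y_\sigma''\ge4\ee^{-2\sigma t}\int_{B_1}|Dz_t-(2+\sigma)Dw_t|^2\qquad(\sigma_0\le\sigma\le\sigma_1).
\end{equation}
The function $Y_{\sigma_0}$ is bounded and convex on $(-\infty,0]$, hence nondecreasing. Let $\sigma_*$ be the largest $\sigma\in[\sigma_0,\sigma_1]$ for which $Y_\sigma$ is nondecreasing. If $\sigma_*=\sigma_1$, then $J(t)\le\widetilde J(0)\ee^{2\sigma_1t}$ and we are done.

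Assume $\sigma_*<\sigma_1$, and put $\lambda=2+\sigma_*\in(2,5/2)$. For $\sigma\in(\sigma_*,\sigma_1]$ the convex function $Y_\sigma$ is decreasing near $-\infty$. Hence $\widetilde J'/\widetilde J\to2\sigma_*$ as $t\to-\infty$. Since $2\sigma_*<3\sigma_0$, it follows that
\begin{equation}\label{regvar}
 \widetilde J(t)/J(t)\to1,\qquad J(t+s)/J(t)\to\ee^{2\sigma_*s}\quad\text{for each }s.
\end{equation}
Also $0\le Y_{\sigma_*}'(t)=o(\ee^{-2\sigma_*t}J(t))$. Integrate \eqref{Y} over $[t+s,t+s+1]$ for fixed $s$ and rescale. This gives
\begin{equation}\label{homog}
 \int_{B_R}|Dz_t-\lambda Dw_t|^2=o(J(t))\qquad\text{for each }R>0.
\end{equation}

By \eqref{regvar} and Lemma~\ref{convex}, the functions $w_t/J(t)^{1/2}$ are locally uniformly Lipschitz. Along some sequence $t_j\to-\infty$ they converge locally uniformly; call them $W_j$ and the limit $W$. The sets $\Lambda_{t_j}$ collapse locally onto $\{y_n=0\}$, so the convergence is smooth away from this plane. In particular $DW_j\to DW$ in $L^2_{\rm loc}$, and $\int_{B_1}|DW|^2=1$. The limit is superharmonic, and harmonic off the plane.

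By \eqref{homog}, $y\cdot DW-\lambda W$ is constant in each half-space. It tends to zero at the origin, so $W$ is homogeneous of degree $\lambda$. The odd part of $W$ in $y_n$ is harmonic in $\R^n$ by reflection, and therefore vanishes.

For $e\perp e_n$, let $\phi_j$ be $|\partial_eW_j|$ or $(\partial_{ee}W_j)^-$. These functions are subharmonic and vanish a.e.\ on $\Lambda_{t_j}$, so $\int DW_j\cdot D(\eta\phi_j)=0$. Caccioppoli's inequality bounds first $\partial_eW_j$ and then $(\partial_{ee}W_j)^-$ in $H^1_{\rm loc}$. Passing to weak limits, we see that $W$ satisfies all hypotheses of Lemma~\ref{gap}. So $W=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rates}]
If $d=0$, then (F2) shows that $x_0$ is an isolated point of $\Lambda$. If $A_{x_0}$ has a negative eigenvalue, Lemma~\ref{semiconvex}(a) shows that $\Lambda$ has measure zero near $x_0$. In both cases $\Delta u=1$ near $x_0$. Then $u$ is analytic there, and both estimates hold with $r$ in place of $\omega_k(r)$.

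In the remaining case, apply Lemma~\ref{decay} or Lemma~\ref{top} to the normalized solutions $u_{x,\rho}$ and decrease $\rho$. This proves the first estimate. Put $Q_x=u(x)+q_x(\cdot-x)$ and $r=|x-x'|$. Then $|Q_x-Q_{x'}|\le Cr^2\omega_k(r)$ in $B_r(x)$. By equivalence of norms on polynomials,
\begin{equation}\label{whitney}
 |D^j(Q_x-Q_{x'})(x)|\le Cr^{2-j}\omega_k(r)\qquad(j=0,1,2).
\end{equation}
The case $j=2$ is the second estimate.
\end{proof}

\subsection{The covering manifolds}
The position of the top stratum is governed by the odd part of $w$, an idea also used in \cite{FRS}. This part turns out to be much smaller than $w$. Let $R$ be the reflection in $\{y_n=0\}$ and put $f^o=\frac12(f-f\circ R)$. Parity always refers to $y_n$.

\begin{lemma}\label{odd}
Let $u$ be normalized with $q_0=y_n^2/2$, and let $0<\alpha<1/2$. There is an odd homogeneous cubic polynomial $p$, with coefficients bounded by $C=C(n,\alpha)$, such that
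$$
 \Big|\int(w^o-p)\phi\Big|\le Cr^{3+\alpha}
$$
whenever $r\le1/4$, $\phi\in C_c^2(B_r)$ and $|D^j\phi|\le r^{-n-j}$ for $j\le2$.
\end{lemma}

\begin{proof}
By Lemma~\ref{top}, $|y_n|\le C|y|^{3/2}$ on $\Lambda\cap B_1$. Hence $\int_{\Lambda\cap B_s}|y_n|\le Cs^{n+2}$. Let $K_j(x,y)$ be $\Phi(x-y)$ minus its Taylor polynomial of degree $j$ in $x$ at $0$. Its odd parts in $x$ and in $y$ coincide. By \eqref{jets},
\begin{equation}\label{rep}
 w(x)=h(x)+\int_{\Lambda\cap B_1}K_2(x,y)\,dy,
\end{equation}
where $h$ is harmonic and bounded in $B_1$, with $h=O(|x|^3)$. For $y\in\Lambda\cap B_1$ and $r\le1/4$ we have
$$
 \int_{B_r}|D_xK_2^o(x,y)|\,dx\le C|y_n|
 \begin{cases}
 \log(1/|y_n|)+(r/|y|)^{n+1},&|y|\le2r,\\
 (r/|y|)^{n+2},&|y|>2r.
 \end{cases}
$$
The logarithm comes from the $L^1$ modulus of continuity of $D\Phi$. The other terms come from the mean value theorem on the segment $[y,Ry]$, which stays at distance at least $0.9|y|$ from $0$. Integrating over dyadic shells in $y$, we obtain
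\begin{equation}\label{oddL1}
 \int_{B_r}|Dw^o|\le Cr^{n+2}\log(2/r).
\end{equation}
For $1/4\le r\le1$ this bound is trivial.

Let $\psi\in C_c^2(B_s)$ be odd, with $s\le1$. Write $\psi=y_n\widetilde\psi$, where $\widetilde\psi$ is even and $|D\widetilde\psi|\le C\|D^2\psi\|_\infty$. Since $\partial_nw\,\Delta w=y_n\chi_\Lambda$,
$$
 \int_\Lambda\psi=\int\Big(\tfrac12|Dw|^2\partial_n\widetilde\psi-\partial_nw\,Dw\cdot D\widetilde\psi\Big).
$$
By parity, the right side vanishes if $w$ is replaced by its even part. Thus Lemma~\ref{top} and \eqref{oddL1} give
$$
 \Big|\int_\Lambda\psi\Big|\le C\|D^2\psi\|_\infty\sup_{B_s}|Dw|\int_{B_s}|Dw^o|
 \le C\|D^2\psi\|_\infty s^{n+3+\alpha}.
$$
Now let $\Psi$ be odd, with $|D^j\Psi(y)|\le|y|^{-n-1-j}\min\{1,\delta/|y|\}$ for $j\le2$ and some $\delta\le1$. Decompose $\Psi$ by a fixed smooth radial dyadic partition of unity, and bound the outermost piece by its supremum. We get
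\begin{equation}\label{dyadic}
 \Big|\int_{\Lambda\cap B_1}\Psi\Big|\le C\sum_{s=2^{-i},\ i\ge0}s^\alpha\min\{1,\delta/s\}\le C\delta^\alpha,
\end{equation}
where the integral means the sum of the integrals of the pieces.

The kernel $K_2^o-K_3^o$ is a cubic polynomial in $x$ whose coefficients are odd and homogeneous of degree $-n-1$ in $y$. By \eqref{dyadic} with $\delta=1$, we may define $p$ as the cubic Taylor polynomial of $h^o$ plus $\int_{\Lambda\cap B_1}(K_2^o-K_3^o)\,dy$. Then \eqref{rep} gives
$$
 \int(w^o-p)\phi=O(r^4)+\int_{\Lambda\cap B_1}\Psi,\qquad\Psi(y)=\int K_3^o(x,y)\phi(x)\,dx.
$$
For $j\le2$ we have $|D^j\Psi|\le Cr^3|y|^{-n-1-j}\min\{1,r/|y|\}$. This follows from Taylor's formula if $|y|>2r$, and from $|\Phi*D^j\phi|\le Cr^{2-n-j}$ otherwise. Apply \eqref{dyadic} with $\delta=r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{manifolds}]
We have already seen that points of $\Sigma_0$ are isolated. Let $x_0\in\Sigma_d$ with $d\ge1$. By \eqref{whitney} and Whitney's extension theorem \cite[Chapter~VI]{St}, there is $F\in C^{2,\omega_k}$ with $DF=0$ and $D^2F=A_x$ at each $x\in\Sigma_d$ near $x_0$. By the implicit function theorem, the equations $\partial_eF=0$, $e\perp\ker A_{x_0}$, define a $d$-dimensional $C^{1,\omega_k}$ manifold containing these points.

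For $d=n-1$ it remains to find such an $F$ in $C^{3,\alpha}$. For $x\in\Sigma_{n-1}$ near $x_0$, write $A_x=\nu_x\otimes\nu_x$ and $\ell_x(y)=\nu_x\cdot(y-x)$. Let $R_x$ be the reflection in $\{\ell_x=0\}$. Let $p_x$ be the cubic of Lemma~\ref{odd} in the original variables, and put $P_x=\frac12\ell_x^2+p_x$. Lemmas~\ref{top} and~\ref{odd} give
$$
 u=P_x+f_x+g_x,\qquad f_x\circ R_x=f_x,\qquad|Df_x(y)|\le C|y-x|^{3/2},
$$
where $g_x$ is $O(r^{3+\alpha})$ when tested on $B_r(x)$ as in Lemma~\ref{odd}.

Take two such points. Choose coordinates in which one is $0$, with $\nu_0=e_n$. Call the other $x$, and let $r=|x|$ and $\delta=r^{-1}\sup_{B_r}|\ell_x-y_n|$. By \eqref{whitney}, $\delta\le Cr^{1/2}$ for a suitable sign of $\nu_x$. In $B_r$ we have $|R_x-R|\le C\delta r$, and so
$$
 |f_x^o|=\tfrac12|f_x\circ R_x-f_x\circ R|\le C\delta r^{5/2}.
$$
Test the identity $(P_x-P_0)^o=g_0-g_x^o-f_x^o$ and use equivalence of norms on cubic polynomials. We obtain
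\begin{equation}\label{Podd}
 \sup_{B_r}|(P_x-P_0)^o|\le C(\delta r^{5/2}+r^{3+\alpha}).
\end{equation}

Write $\ell_x=\beta y_n+\ell'(y')$, where $\beta=1-O(\delta^2)$ and $\sup_{B_r}|\ell'|$ is comparable to $\delta r$. The odd part of $\frac12(\ell_x^2-y_n^2)$ is $\beta y_n\ell'$, whose supremum over $B_r$ is at least $c\delta r^2$. Its even part is $O(\delta^2r^2)$. Since $p_0$ and $p_x$ are $O(r^3)$, \eqref{Podd} forces $\delta\le Cr$ for small $r$. The even part of $p_x$ equals $\frac12(p_x\circ R-p_x\circ R_x)=O(\delta r^3)$. So the even part of $P_x-P_0$ is $O(r^4)$, and \eqref{Podd} yields $\sup_{B_r}|P_x-P_0|\le Cr^{3+\alpha}$.

These are Whitney's conditions of class $C^{3,\alpha}$ for the jets $P_x$. With $F$ the extension, $\{\partial_{\nu_{x_0}}F=0\}$ is the required hypersurface.
\end{proof}

\subsection{Optimality}

\begin{proof}[Proof of Theorem~\ref{sharp}]
It is enough to give examples with $n=k+1$ and add dummy variables.

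\emph{The case $k=1$.} We use the familiar cusp of order $3/2$; see \cite{Sa}. Near $0$, the map $\varphi(\zeta)=\zeta^2+i\zeta^3$ sends the upper half-plane conformally onto the complement of $\{y_1\ge0,\ |y_2|\le y_1^{3/2}\}$. Let $u=0$ on this cusp and
$$
 u(\varphi(\zeta))=\tfrac14|\varphi(\zeta)|^2-\tfrac12\operatorname{Re}\int_0^\zeta(\xi^2-i\xi^3)\varphi'(\xi)\,d\xi
 \qquad(\operatorname{Im}\zeta>0).
$$
Outside the cusp, with $z=\varphi(\zeta)$, we have $4\partial_zu=\bar z-(\zeta^2-i\zeta^3)$. Hence $\Delta u=1$ there, and $Du$ and $u$ vanish for real $\zeta$. So $u$ solves \eqref{maineq} near $0$. Evaluating the integral gives
$$
 u=\tfrac12y_2^2-\tfrac25\operatorname{Im}\zeta^5+O(|z|^3).
$$
In particular $q_0=y_2^2/2$ and $u(-r,0)=-\frac25r^{5/2}+O(r^3)$.

\emph{Anomalous points.} Let $u$ solve the classical obstacle problem, with $0\in\Sigma_{n-k}$ and $k\ge2$. Write $v_r=u_{0,r}-q_0$ and $\beta(r)=\|v_r\|_{L^2(\partial B_1)}$, and assume that $u\not\equiv q_0$ near $0$. By \cite[Proposition~2.10(a)]{FS}, there is an integer $\lambda_*\ge2$ with the following property. Every sequence $r_j\to0$ has a subsequence along which $v_{r_j}/\beta(r_j)$ converges weakly in $H^1(B_1)$ to a nonzero harmonic polynomial, homogeneous of degree $\lambda_*$. The point is anomalous if $\lambda_*=2$.

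Assume this, and let $\Pi(r)$ be the norm of the projection of $v_r$ onto the harmonic quadratic forms in $L^2(\partial B_1)$. By compactness of traces, $\Pi(r)/\beta(r)\to1$ and $\beta(4r)/\beta(r)\to1$. Since $v_r$ is superharmonic, and harmonic where it is positive, $|v_r|$ is subharmonic. Thus $\sup_{B_2}|v_r|\le C\Pi(r)$ for small $r$.

On $\{u_{0,r}=0\}$ we have $v_r=-q_0$. So within $B_2$ this set lies in $\{|y_\perp|\le\delta\}$, where $\delta=C\Pi^{1/2}$. For $k\ge3$ the density $\vartheta(r)=r^{-n}|\Lambda\cap B_r|$ therefore satisfies $\vartheta\le C\Pi^{k/2}$. For $k=2$, test $\Delta v_r=-\chi_{\{u_{0,r}=0\}}$ with $\eta\log(2/\max\{|y_\perp|,\delta\})$, where $0\le\eta\in C_c^\infty(B_2)$ equals $1$ on $B_1$. The Laplacian of this function has total mass bounded independently of $\delta$. Hence $\vartheta\le C\Pi/\log(1/\Pi)$.

For a harmonic quadratic form $h$, Green's identity gives, as in \cite[Section~3.1]{CFLW},
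$$
 r\frac d{dr}\int_{\partial B_1}v_rh=-\int_{B_1\cap\{u_{0,r}=0\}}h.
$$
So $r|\Pi'|\le C\vartheta$. Consequently $\Pi^{1-k/2}$ for $k\ge3$, and $\log^2(1/\Pi)$ for $k=2$, grows at most linearly in $\log(1/r)$. This is the asserted lower bound.

\emph{Existence of anomalous points.} We adapt the symmetric construction in the appendix of \cite{FS}. Write $y=(s,y')\in\R\times\R^k$. Let $u^\tau$ solve the classical obstacle problem in $\mathcal C=\{|s|<1,\ |y'|<1\}$ with boundary values $\tau(1-s^2)$. By uniqueness, $u^\tau$ is even in $s$ and radial in $y'$. For $0<\sigma<1$, comparison in $\mathcal C\cap\{s>\sigma\}$ gives $u^\tau(s,y')\le u^\tau(2\sigma-s,y')$. Thus $s\,\partial_su^\tau\le0$.

Recall the nondegeneracy estimate: if $u^\tau(0)>0$, then $\sup_{B_r}u^\tau\ge r^2/(2n)$ for $r<1$. Hence $u^\tau(0)=0$ for small $\tau$, while $u^\tau(0)>0$ for large $\tau$. Let $u$ correspond to the largest $\tau$ with $u^\tau(0)=0$. The solutions depend continuously on $\tau$, so nondegeneracy passes to $u$, and $0$ is a free boundary point. It is singular because $u$ is even. Monotonicity gives $u(s,0)=0$, and symmetry then gives $q_0=|y'|^2/(2k)$. If $u=q_0$ near $0$, unique continuation in the connected set $\mathcal C\setminus\{y'=0\}$ would give $u\equiv q_0$. This contradicts the boundary values at $s=1$.

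Any limit $p$ of $v_r/\beta(r)$ is radial in $y'$ and satisfies $s\,\partial_sp\le0$. If $\lambda_*\ne2$, orthogonality of spherical harmonics gives $\int_{\partial B_1}s\,\partial_sp=0$, so $\partial_sp=0$. Then $p$ is a radial harmonic polynomial in $y'$, hence constant, which is impossible. So $\lambda_*=2$.
\end{proof}

\begin{remark}
Every $C^{1,1}_{\rm loc}$ solution of the no-sign obstacle problem solves \eqref{maineq}, and its singular set is $\Sigma(u)\cap\{u=0\}$; see the final remark of \cite{CFLW}. Theorems~\ref{rates} and~\ref{manifolds} therefore hold for that problem, including its top stratum, with no further hypothesis. All the examples above solve the no-sign problem, so the rates are optimal there as well.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AC} I. Athanasopoulos and L. Caffarelli, \emph{Optimal regularity of lower dimensional obstacle problems}, Zap. Nauchn. Sem. POMI 310 (2004).

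\bibitem{Ba} A. Baernstein II, \emph{Symmetrization in Analysis}, Cambridge University Press, 2019.

\bibitem{Ca} L. Caffarelli, \emph{The obstacle problem revisited}, J. Fourier Anal. Appl. 4 (1998).

\bibitem{CS} L. Caffarelli and J. Salazar, \emph{Solutions of fully nonlinear elliptic equations with patches of zero gradient: existence, regularity and convexity of level curves}, Trans. Amer. Math. Soc. 354 (2002).

\bibitem{CSS} L. Caffarelli, J. Salazar and H. Shahgholian, \emph{Free-boundary regularity for a problem arising in superconductivity}, Arch. Ration. Mech. Anal. 171 (2004).

\bibitem{CaSh} L. Caffarelli and H. Shahgholian, \emph{The structure of the singular set of a free boundary in potential theory}, Izv. Nats. Akad. Nauk Armenii Mat. 39 (2004).

\bibitem{CFL} S. Chen, Y. Feng and Y. Li, \emph{A note on the singular set of the no-sign obstacle problem}, arXiv:2204.11426.

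\bibitem{CFLW} S. Chen, Y. Feng, Y. Li and X. Wang, \emph{The singular set of the superconductivity free boundary problem}, arXiv preprint, April 2026.

\bibitem{CSV} M. Colombo, L. Spolaor and B. Velichkov, \emph{A logarithmic epiperimetric inequality for the obstacle problem}, Geom. Funct. Anal. 28 (2018).

\bibitem{DKP} A. Di Castro, T. Kuusi and G. Palatucci, \emph{Local behavior of fractional $p$-minimizers}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016).

\bibitem{FRS} A. Figalli, X. Ros-Oton and J. Serra, \emph{Generic regularity of free boundaries for the obstacle problem}, Publ. Math. IH\'ES 132 (2020).

\bibitem{FS} A. Figalli and J. Serra, \emph{On the fine structure of the free boundary for the classical obstacle problem}, Invent. Math. 215 (2019).

\bibitem{FrS} F. Franceschini and O. Savin, \emph{A note on the frequency gaps between integers in the thin obstacle problem}, arXiv:2412.13425.

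\bibitem{FH} S. Friedland and W. K. Hayman, \emph{Eigenvalue inequalities for the Dirichlet problem on spheres and the growth of subharmonic functions}, Comment. Math. Helv. 51 (1976).

\bibitem{JS} S. Jeon and H. Shahgholian, \emph{Remarks on the fine structure of the free boundary (the no-sign obstacle problem)}, arXiv:2506.21942.

\bibitem{PSU} A. Petrosyan, H. Shahgholian and N. Uraltseva, \emph{Regularity of Free Boundaries in Obstacle-Type Problems}, Grad. Stud. Math. 136, Amer. Math. Soc., 2012.

\bibitem{Sa} M. Sakai, \emph{Regularity of a boundary having a Schwarz function}, Acta Math. 166 (1991).

\bibitem{St} E. M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\end{thebibliography}

\end{document}
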